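\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ot}{\otimes}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\CFK}{\mathit{CFK}}
\newcommand{\CFA}{\mathit{CFA}}
\newcommand{\CFD}{\mathit{CFD}}

\title[Unknotting numbers of satellite knots]{The unknotting number of a satellite knot is at least its winding number}
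\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a satellite knot with nontrivial companion and winding number $w$ has unknotting number at least $|w|$, whatever the pattern. This follows from a sharp lower bound for the torsion order of its knot Floer homology. We also deduce that the least fusion number of a ribbon satellite knot with winding number $w\neq 0$ is exactly $|w|$. The proof turns the bordered Floer invariant of the pattern into a module over the Auslander order of the node $xy=0$, which is mirror to the pair-of-pants. The winding number can be read off from the support of this module.
\end{abstract}

\maketitle

\section{Introduction}

A satellite knot $P(C)$ is obtained from a knot $P$ in the solid torus, the pattern, by tying the solid torus into a knot $C\subset S^3$, the companion. The winding number $w$ is the class of $P$ in the first homology of the solid torus. It goes back to Schubert \cite{Sch1,Sch2} that the genus and the bridge number of $P(C)$ are at least $|w|$ times those of $C$.

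Much less is known about the unknotting number $u$. Assume that $C$ is nontrivial and that $P$ is not the core. Scharlemann and Thompson \cite{ST1,ST2} proved that $u(P(C))\ge 2$ when $w\ne0$. Hom, Lidman and Park \cite{HLP} proved that the $(p,q)$-cable of $C$ has unknotting number at least $p$. They proposed that the winding number should give a lower bound for every pattern, conjecturally $|w|+1$. Their proof uses the torsion order $\Ord(K)$, which is the least $k\geq 0$ such that $U^k$ kills the torsion submodule of the $\F[U]$-module $\HFK^-(K)$. By a theorem of Alishahi and Eftekhary \cite{AE}, $\Ord(K)\le u(K)$.

For a general pattern one cannot hope to compute $\HFK^-(P(C))$, so we use an idea from mirror symmetry. Lekili and Polishchuk \cite{LP} study the wrapped Fukaya category of a pair-of-pants by adding stops, after which the morphisms between the generating Lagrangians form an ordinary algebra. They identify this algebra with a categorical resolution of the mirror. In dimension one the mirror is the node, with coordinate ring
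\[ R=\F[x,y]/(xy), \]
and the algebra is the Auslander order $\End_R(R/(y)\oplus R\oplus R/(x))$ of \cite{BD}. It is described by the quiver with relations
\begin{equation}\label{quiver}
\bullet\ \underset{j_x}{\overset{i_x}{\rightleftarrows}}\ \bullet\ \underset{i_y}{\overset{j_y}{\rightleftarrows}}\ \bullet\ ,
\qquad j_yi_x=0=j_xi_y .
\end{equation}
The bordered Floer invariants of the pattern and of the companion live on a punctured torus, and cutting this torus along a meridian gives a pair-of-pants. Pairing the invariant of the pattern with three arcs, we obtain a representation of \eqref{quiver} in differential $\F[U]$-modules. We need very little information about its middle term $M$. It is finitely generated over $R[U]$, and, up to interchanging $x$ and $y$, its support contains the curve
\[ x=U^{|w|},\qquad y=0 . \]

To see how this is used, let $C$ be the figure-eight knot. Its knot Floer complex over $R$ has the Koszul complex on $x,y$ as a summand. The tensor product of this summand with $M$ is the cone of $x$ acting on $X=\Cone(y\colon M\to M)$, so its homology contains $H(X)/xH(X)$. The information about the support gives a surjection $H(X)\to\F[U]$ under which $x$ becomes $U^{|w|}$. Hence $H(X)/xH(X)$ surjects onto $\F[U]/(U^{|w|})$, and this accounts for torsion of order at least $|w|$ in $\HFK^-(P(C))$.

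\subsection{New results}

Our main theorem makes no assumption on the pattern.

\begin{thm}\label{main}
Let $C\subset S^3$ be a nontrivial knot and let $P$ be a pattern with winding number $w$. Then
\[ \Ord(P(C))\ \ge\ |w|\cdot\max\{1,\ \Ord(C)-1\}. \]
If $C$ or its mirror is an L-space knot, then $\Ord(P(C))\ge |w|\cdot\Ord(C)$.
\end{thm}

Recall that the fusion number of a ribbon knot is the least number of bands in a ribbon disk for it. The alternation number of a knot is the least number of crossing changes needed to make it alternating.

\begin{cor}\label{maincor}
Let $K$ be a satellite knot with nontrivial companion and winding number $w$.
\begin{enumerate}
\item[(i)] One has $u(K)\ge |w|$. The same bound holds for the proper rational unknotting number.
\item[(ii)] If $K$ is ribbon, then its fusion number is at least $|w|$.
\item[(iii)] The alternation number and the Turaev genus of $K$ are at least $|w|-1$.
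\end{enumerate}
\end{cor}

The inequality $\Ord(P(C))\ge|w|$ and part (ii) are sharp for every $w\neq0$. Indeed, Hom, Kang and Park \cite{HKP} showed that the $(p,1)$-cable of a ribbon knot of fusion number one has fusion number $p$, and the torsion order is at most the fusion number \cite{JMZ}.

Part (i) is one less than the conjectural bound $|w|+1$, which we do not prove in general. By the examples just mentioned, the torsion order alone cannot give it. Theorem \ref{main} does give $u(P(C))\ge 2|w|$, and hence the conjectural bound, for every pattern with $w\ne0$ in two situations. One is when $\Ord(C)\ge3$. The other is when $C$ or its mirror is an L-space knot with $\Ord(C)\ge2$, for example a torus knot $T_{p,q}$ with $p,q\ge3$.

\subsection{Relation to other works}

The closest earlier result is the theorem of \cite{HLP} on cables and iterated cables. It rests on the cabling formula of Hanselman and Watson \cite{HW} for the immersed curves of \cite{HRW}. The satellite formulas of \cite{CH} and \cite{CZZ} give access to further families, such as $(1,1)$-patterns and L-space patterns. These methods require explicit knowledge of the Floer invariant of the pattern. To the best of our knowledge, no lower bound for $u(P(C))$ growing with $|w|$ was known for arbitrary patterns.

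From bordered Floer homology we use the pairing theorem and the description of a knot complement due to Lipshitz, Ozsv\'ath and Thurston \cite{LOT}. Kotelskiy, Watson and Zibrowius \cite{KWZ} interpreted this description in terms of Fukaya categories, by viewing complexes over $R$ as curves and then adding a handle to the surface. Proposition \ref{cone} is a version of their observation in which $R$ acts strictly. It is also analogous to Zemke's bordered form of the mapping cone formula \cite{Z}. Mirror symmetry between the punctured torus and the nodal cubic is due to Lekili and Perutz \cite{LPe}. These works and \cite{LP} motivate our constructions, but the proofs below do not depend on them.

In Sec.\ \ref{review} we collect the results from Floer theory that we need. In Sec.\ \ref{Aside} we construct the module $M$ and an exact triangle relating it to $\HFK^-(P(C))$. Sec.\ \ref{Bside} consists of commutative algebra over the node. The two sides are combined in Sec.\ \ref{proofs}.

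\medskip

\noindent
{\it Conventions}. We work over $\F=\Z/2$. A differential module is a module with an endomorphism of square zero, and $H(X)$ denotes its homology. Homological gradings play no role in the proof of Theorem \ref{main}, and we omit them.

\section{A brief review of the Floer homology of satellites}\label{review}

\subsection{The knot Floer complex}

To a knot $C\subset S^3$ one associates a finitely generated free complex $\CFK(C)$ over $\F[x,y]$, well defined up to homotopy equivalence \cite{OS,Ra}. Here $x$ records vertical arrows and $y$ records horizontal ones. We take a reduced model, so that setting $x=y=0$ gives the vector space $V=\widehat{\HFK}(C)$ with zero differential. Setting $x=0$ and $y=U$ gives a complex with homology
\[ \HFK^-(C)\simeq \F[U]\oplus\bigoplus_{i=1}^r\F[U]/(U^{\ell_i}),\qquad \ell_i\ge1 . \]
Thus $\dim V=2r+1$ and $\Ord(C)=\max_i\ell_i$.

The homotopy type of $\CFK(C)$ does not change when $x$ and $y$ are interchanged. Mirroring the knot dualizes the complex, and so preserves $\Ord$. If $C$ is nontrivial then $r\ge1$, by genus detection \cite{OSg}.

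Choose a vertically simplified basis and a horizontally simplified basis, as in \cite[Sec.\ 11.5]{LOT}. They give two bases $\xi_0,\dots,\xi_{2r}$ and $\eta_0,\dots,\eta_{2r}$ of $V$. The vertical arrows go from $\xi_{2i-1}$ to $\xi_{2i}$ and the horizontal arrows go from $\eta_{2i-1}$ to $\eta_{2i}$, both with length $\ell_i$. We denote the dual bases by $\xi_j^*$ and $\eta_j^*$, and record these data in the differential $R$-module
\begin{equation}\label{E}
E(C)=R\ot V,\qquad
\partial v=\sum_{i=1}^r \xi_{2i-1}^*(v)\,x^{\ell_i}\xi_{2i}+\sum_{i=1}^r\eta_{2i-1}^*(v)\,y^{\ell_i}\eta_{2i}.
\end{equation}

Let $\Phi,\Psi\in\End(V)$ be the coefficients of $x$ and $y$ in $\partial$. The linear part of a reduced differential does not depend on the choice of basis. So $\Phi$ and $\Psi$ are also the coefficients of $x$ and $y$ in the differential of $\CFK(C)$. That differential squares to zero over $\F[x,y]$, and its quadratic terms give
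\begin{equation}\label{relations}
\Phi^2=\Psi^2=0,\qquad \Phi\Psi=\Psi\Phi .
\end{equation}
Mirroring replaces $\Phi$ and $\Psi$ by their transposes.

\subsection{The complement of the companion}

The torus algebra $\cA$ has idempotents $\iota_0,\iota_1$ and generators $\rho_1,\rho_3\in\iota_0\cA\iota_1$ and $\rho_2\in\iota_1\cA\iota_0$, subject to
\[ \rho_2\rho_1=\rho_3\rho_2=0 . \]
We write $\rho_{23}=\rho_2\rho_3$ and $\rho_{123}=\rho_1\rho_2\rho_3$. By a \emph{type D structure} we mean a differential left $\cA$-module whose underlying module is a direct sum, possibly infinite, of copies of $\cA\iota_0$ and $\cA\iota_1$. We specify it by listing generators, their idempotents and their differentials.

The following is \cite[Thm.\ 11.26 and Thm.\ A.11]{LOT}, for a framing $n>2\tau(C)$.

\begin{thm}\label{CFD}
Put $m=n-2\tau(C)\geq1$. The invariant $\widehat{\CFD}$ of the $n$-framed complement of $C$ is homotopy equivalent to the following type D structure $D(C)$. Its space of generators in the idempotent $\iota_0$ is $V$. Its generators in the idempotent $\iota_1$ are $\kappa^i_k,\lambda^i_k$, for $1\le i\le r$ and $1\le k\le\ell_i$, and $\sigma_1,\dots,\sigma_m$. The differential is given by the chains
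\begin{align*}
&\xi_{2i}\xrightarrow{\rho_{123}}\kappa^i_1\xrightarrow{\rho_{23}}\cdots\xrightarrow{\rho_{23}}\kappa^i_{\ell_i}\xleftarrow{\rho_1}\xi_{2i-1},\\
&\eta_{2i-1}\xrightarrow{\rho_3}\lambda^i_{\ell_i}\xrightarrow{\rho_{23}}\cdots\xrightarrow{\rho_{23}}\lambda^i_1\xrightarrow{\rho_2}\eta_{2i},\\
&\xi_0\xrightarrow{\rho_{123}}\sigma_1\xrightarrow{\rho_{23}}\cdots\xrightarrow{\rho_{23}}\sigma_m\xrightarrow{\rho_2}\eta_0 .
\end{align*}
\end{thm}

In particular, the differential of $v\in V$ is
\begin{equation}\label{dv}
\xi_0^*(v)\rho_{123}\sigma_1+\sum_{i=1}^r\Bigl(\xi_{2i}^*(v)\rho_{123}\kappa_1^i+\xi_{2i-1}^*(v)\rho_1\kappa^i_{\ell_i}+\eta_{2i-1}^*(v)\rho_3\lambda^i_{\ell_i}\Bigr).
\end{equation}

The algebra $\cA$ has a finite resolution $\cP_\bullet\to\cA$ by finitely generated projective bimodules, namely its Koszul resolution. The generators correspond to the two idempotents, the three arrows, the two relations and the word $\rho_3\rho_2\rho_1$. This resolution is homogeneous for any assignment of degrees to the arrows.

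\begin{lem}\label{flat}
For every type D structure $Y$, the functor $-\ot_{\cA}Y$ preserves quasi-isomorphisms of differential right $\cA$-modules.
\end{lem}

\begin{proof}
Let $X$ be acyclic. Since $Y$ is projective as a module, $X\ot_{\cA}\cP_\bullet\ot_{\cA}Y$ is a finite resolution of $X\ot_{\cA}Y$ by differential vector spaces. Its terms are direct sums of the spaces $X\iota_a\ot_{\F}\iota_bY$, which are acyclic. Hence $X\ot_{\cA}Y$ is acyclic.
\end{proof}

\subsection{The pattern}

Give the solid torus containing $P$ the bordered structure for which gluing it to the $n$-framed complement of $C$ produces $(S^3,P(C))$. Represent $P$ by an admissible bordered Heegaard diagram with basepoints $z$ and $z'$, where $z$ lies on the boundary. Counting curves which avoid $z$, with weight $U^{n_{z'}}$, defines a right $A_\infty$-module $\CFA^-(P)$ over $\cA$. It is free of finite rank over $\F[U]$. The pairing theorem \cite[Thm.\ 11.19]{LOT} says that the derived tensor product of $\CFA^-(P)$ with $D(C)$ has homology $\HFK^-(P(C))$, as an $\F[U]$-module.

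Setting $U=1$ forgets $z'$ and gives the invariant of the solid torus itself. By \cite[Lem.\ 11.22]{LOT}, this invariant has a model with one generator $l_0$, whose nontrivial operations are
\[ m_{k+3}(l_0,\rho_3,\underbrace{\rho_{23},\dots,\rho_{23}}_k,\rho_2)=l_0,\qquad k\ge0 . \]
This is the minimal model of the differential right module $L$ with basis $l_0\in L\iota_0$ and $l_1,l_2\in L\iota_1$, where
\begin{equation}\label{L}
dl_1=l_2,\qquad l_0\rho_3=l_2,\qquad l_1\rho_2=l_0,\qquad l_1\rho_{23}=l_2 ,
\end{equation}
and all other products with paths of positive length vanish.

\begin{lem}\label{N}
There are an integer $c=\pm w$ and a differential right $\cA[U]$-module $N$ with the following properties.
\begin{enumerate}
\item[(a)] $N$ is free of finite rank over $\F[U]$.
\item[(b)] $N$ is $\Z$-graded with differential of degree $0$, where $\deg U=-1$, $\deg\rho_1=\deg\rho_2=0$ and $\deg\rho_3=-c$.
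\item[(c)] $H(N\ot_{\cA}D(C))\simeq\HFK^-(P(C))$ as $\F[U]$-modules.
\item[(d)] $N/(U-1)N$ is quasi-isomorphic to $L$.
\end{enumerate}
\end{lem}

\begin{proof}
We first grade $\CFA^-(P)$. For a domain $B$ with $n_z(B)=0$, let $r_3(B)$ be its multiplicity along the boundary interval $\rho_3$. Since the bordered manifold is a solid torus, any two generators are connected by such a domain. The periodic domains are the multiples of a domain $B_0$ representing the meridian disk. Its boundary is $\rho_2+\rho_3$, as it is in the diagram with the single generator $l_0$. The number $c=n_{z'}(B_0)$ is, up to sign, the algebraic intersection number of the meridian disk with $P$. So $c=\pm w$.

It follows that $n_{z'}(B)-c\,r_3(B)$ depends only on the initial generator $\mathbf a$ and the final generator $\mathbf b$ of $B$. This quantity is additive, so we can write it as $\deg\mathbf b-\deg\mathbf a$. With the degrees in (b), all operations of $\CFA^-(P)$ then have degree zero.

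Now view $\cP_\bullet$ as a bounded type D structure with a commuting right action of $\cA$, and put $N=\CFA^-(P)\boxtimes\cP_\bullet$. This is a differential module with no higher operations, and it is quasi-isomorphic to $\CFA^-(P)$. It satisfies (a) and (b). The construction commutes with setting $U=1$, which gives (d). Finally, $N\ot_{\cA}D(C)$ computes the derived tensor product by Lemma \ref{flat}, which gives (c).
\end{proof}

These four properties are all that we will use about the pattern.

\section{A-side}\label{Aside}

\subsection{Three arcs and the Auslander order}

Let $\Theta$ be the type D structure with a generator $e$ in the idempotent $\iota_0$, generators $\mu_k,\nu_k$ $(k\ge1)$ in the idempotent $\iota_1$, and differential given by
\[ \cdots\xrightarrow{\rho_{23}}\nu_2\xrightarrow{\rho_{23}}\nu_1\xrightarrow{\rho_2}e\xrightarrow{\rho_{123}}\mu_1\xrightarrow{\rho_{23}}\mu_2\xrightarrow{\rho_{23}}\cdots \]
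One can picture $\Theta$ as an arc in the punctured torus whose ends spiral onto a meridian from its two sides. Define $\cA$-linear endomorphisms $x$ and $y$ of $\Theta$ by
\begin{align*}
x(e)&=\rho_1\mu_1,& x(\mu_k)&=\mu_{k+1},& x(\nu_k)&=0,\\
y(e)&=\rho_3\nu_1,& y(\mu_k)&=0,& y(\nu_k)&=\nu_{k+1}.
\end{align*}

\begin{lem}
The maps $x$ and $y$ commute with the differential and satisfy $xy=yx=0$. Thus $R$ acts on $\Theta$.
\end{lem}

\begin{proof}
The relations $xy=yx=0$ are immediate. Commutation with the differential is clear on all generators other than $e$ and $\nu_1$. For these two we have
\begin{align*}
x(de)&=\rho_{123}\mu_2=d(\rho_1\mu_1),& x(d\nu_1)&=\rho_2\rho_1\mu_1=0,\\
y(de)&=0=\rho_3\rho_2e=d(\rho_3\nu_1),& y(d\nu_1)&=\rho_{23}\nu_1=d\nu_2 .\qedhere
\end{align*}
\end{proof}

Let $\Theta^x\subset\Theta$ be the substructure generated by the $\mu_k$, and put $\Theta^y=\Theta/\Theta^x$. Then $y$ acts by zero on $\Theta^x$, and $x$ acts by zero on $\Theta^y$. We have $R$-linear chain maps
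\begin{equation}\label{arcs}
\Theta^x\ \underset{j_x}{\overset{i_x}{\rightleftarrows}}\ \Theta\ \underset{i_y}{\overset{j_y}{\rightleftarrows}}\ \Theta^y .
\end{equation}
Here $i_x$ is the inclusion, $j_y$ is the projection, and $j_x$ and $i_y$ are induced by $x$ and $y$. These maps satisfy the relations \eqref{quiver} of the Auslander order, and
\begin{equation}\label{ji}
i_xj_x=x,\qquad j_xi_x=x,\qquad i_yj_y=y,\qquad j_yi_y=y .
\end{equation}

Next we describe the localizations of $\Theta$. Let $\Omega$ be the type D structure with generators $\omega_k$ $(k\in\Z)$ in the idempotent $\iota_1$ and with $d\omega_k=\rho_{23}\omega_{k+1}$. It has the automorphism $t\colon\omega_k\mapsto\omega_{k+1}$. Define $f_x,f_y\colon\Theta\to\Omega$ by
\begin{align*}
f_x(e)&=\rho_1\omega_0,& f_x(\mu_k)&=\omega_k,& f_x(\nu_k)&=0,\\
f_y(e)&=\rho_3\omega_0,& f_y(\mu_k)&=0,& f_y(\nu_k)&=\omega_{-k}.
\end{align*}
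The same computation as in the lemma shows that these are chain maps. They satisfy
\begin{equation}\label{intertwine}
f_xx=tf_x,\qquad f_xy=0,\qquad f_yy=t^{-1}f_y,\qquad f_yx=0 .
\end{equation}
By \eqref{ji}, the map $i_x$ becomes invertible after inverting $x$. So $f_x$ induces an isomorphism $\Theta[x^{-1}]\simeq\Omega$. In the same way $y$ maps $\Theta$ into the span of the $\nu_k$, and $f_y$ induces an isomorphism $\Theta[y^{-1}]\simeq\Omega$.

\subsection{Gluing the two branches}

Write $E=E(C)$. By \eqref{E} and \eqref{intertwine}, both $f_x\ot\xi_0^*$ and $f_y\ot\eta_0^*$ are chain maps from $\Theta\ot_RE=\Theta\ot V$ to $\Omega$. With $m$ as in Theorem \ref{CFD}, put
\[ f=f_x\ot\xi_0^*+t^{m+1}f_y\ot\eta_0^*\colon\ \Theta\ot_RE\to\Omega . \]

\begin{prop}\label{cone}
The type D structures $\Cone(f)$ and $D(C)$ are homotopy equivalent.
\end{prop}

\begin{proof}
We omit tensor signs. The cone is generated by the elements $ev$ for $v\in V$, together with the $\mu_k\xi_j$, the $\nu_k\eta_j$ and the $\omega_k$. Since $x^\ell(e)=\rho_1\mu_\ell$ and $y^\ell(e)=\rho_3\nu_\ell$, its differential is given by $d\omega_k=\rho_{23}\omega_{k+1}$ and
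\begin{align*}
d(ev)&=\rho_{123}\mu_1v+\sum_{i=1}^r\Bigl(\xi_{2i-1}^*(v)\rho_1\mu_{\ell_i}\xi_{2i}+\eta_{2i-1}^*(v)\rho_3\nu_{\ell_i}\eta_{2i}\Bigr)\\
&\qquad+\xi_0^*(v)\rho_1\omega_0+\eta_0^*(v)\rho_3\omega_{m+1},\\
d(\mu_k\xi_j)&=(d\mu_k)\xi_j+\begin{cases}\mu_{k+\ell_i}\xi_{2i}&j=2i-1,\\ \omega_k&j=0,\\ 0&\text{otherwise},\end{cases}\\
d(\nu_k\eta_j)&=(d\nu_k)\eta_j+\begin{cases}\nu_{k+\ell_i}\eta_{2i}&j=2i-1,\\ \omega_{m+1-k}&j=0,\\ 0&\text{otherwise}.\end{cases}
\end{align*}

For $1\le i\le r$, consider the generators
\[ \mu_k\xi_{2i-1}\ (k\ge1),\qquad \mu_k\xi_0\ (k>m),\qquad \mu_k\xi_{2i}\ (k>\ell_i),\qquad \omega_k\ (k>m). \]
They span a substructure $S$. It is the cone of an isomorphism from the span of the first two families to the span of the last two, so it is contractible.

In $\Cone(f)/S$ put
\begin{gather*}
\hat v=ev+\xi_0^*(v)\rho_1\nu_{m+1}\eta_0,\qquad
\sigma_k=\mu_k\xi_0+\nu_{m+1-k}\eta_0\quad(1\le k\le m),\\
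\kappa^i_k=\mu_k\xi_{2i},\qquad \lambda_k^i=\nu_k\eta_{2i}\quad(1\le k\le\ell_i).
\end{gather*}
Since $\rho_2\rho_1=0$, we have $\rho_2\hat v=\rho_2ev$. Hence $d\sigma_m=\rho_2\hat\eta_0$ and $d\lambda_1^i=\rho_2\hat\eta_{2i}$. The remaining differentials of the $\sigma_k$, $\kappa^i_k$ and $\lambda^i_k$ are the $\rho_{23}$-arrows of Theorem \ref{CFD}, and $d\kappa^i_{\ell_i}=0$. Next,
\[ d(\rho_1\nu_{m+1}\eta_0)=\rho_{123}\nu_m\eta_0+\rho_1\omega_0 . \]
So the two terms $\xi_0^*(v)\rho_1\omega_0$ cancel in $d\hat v$. Expanding $\mu_1v$ in the basis $\xi_j$, we find that $d\hat v$ equals \eqref{dv}. Thus these elements generate a copy of $D(C)$ in $\Cone(f)/S$.

The quotient by this copy is the type D structure on the generators
\[ \nu_k\eta_{2i-1}\ (k\ge1),\qquad \nu_k\eta_0\ (k\ge1),\qquad \nu_k\eta_{2i}\ (k>\ell_i),\qquad\omega_k\ (k\le m). \]
It is again the cone of an isomorphism from the span of the first two families to the span of the last two, so it is contractible. Both short exact sequences that we used split as sequences of $\cA$-modules. Hence the maps
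\[ \Cone(f)\longrightarrow\Cone(f)/S\longleftarrow D(C) \]
are homotopy equivalences.
\end{proof}

\subsection{The module of a pattern}

Let $N$ and $c=\pm w$ be as in Lemma \ref{N}, and set
\[ M=N\ot_{\cA}\Theta,\qquad M^x=N\ot_{\cA}\Theta^x,\qquad M^y=N\ot_{\cA}\Theta^y,\qquad W=H(N\ot_{\cA}\Omega). \]
The first three are differential $R[U]$-modules, and by \eqref{arcs} they form a representation of \eqref{quiver}. They are finitely generated over $R[U]$, because $N$ is finitely generated over $\F[U]$ and every generator of $\Theta$ is obtained from $e$, $\mu_1$ or $\nu_1$ by applying a power of $x$ or $y$.

Localization is exact, so we have isomorphisms
\begin{equation}\label{loc}
H(M^x)[x^{-1}]\simeq H(M)[x^{-1}]\simeq W,\qquad H(M^y)[y^{-1}]\simeq H(M)[y^{-1}]\simeq W .
\end{equation}
Under the first $x$ acts as $t$, and under the second $y$ acts as $t^{-1}$.

\begin{prop}\label{support}
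The $\F[U^{\pm1}]$-module $W[U^{-1}]$ is free of rank one, and $t$ acts on it as $U^{-c}$.
\end{prop}

\begin{proof}
Grade $\Omega$ by $\deg\omega_k=ck$. Then $Y=(N\ot_{\cA}\Omega)[U^{-1}]$ is graded, its differential has degree $0$, and $t$ has degree $c$. Since $U$ is invertible of degree $-1$, we have $Y\simeq Y_0\ot\F[U^{\pm1}]$, where the degree zero part $Y_0$ is isomorphic to $Y/(U-1)Y$.

By Lemmas \ref{flat} and \ref{N}(d), the complex $Y/(U-1)Y$ is quasi-isomorphic to $L\ot_{\cA}\Omega$. By \eqref{L}, the latter has basis $l_1\omega_k$, $l_2\omega_k$ $(k\in\Z)$, with
\[ d(l_1\omega_k)=l_2\omega_k+l_2\omega_{k+1},\qquad d(l_2\omega_k)=0 . \]
Its homology is one-dimensional. Hence $W[U^{-1}]=H(Y)$ is a graded free module of rank one. Its only automorphism of degree $c$ is $U^{-c}$.
\end{proof}

Tensoring Proposition \ref{cone} with $N$ and using Lemma \ref{N}(c), we get the following.

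\begin{cor}\label{triangle}
There is an exact triangle of $\F[U]$-modules
\[ \HFK^-(P(C))\xrightarrow{\ h\ }H(M\ot_RE(C))\xrightarrow{\ f_*\ }W\longrightarrow\HFK^-(P(C)). \]
\end{cor}

\section{B-side}\label{Bside}

In this section $w$ denotes a positive integer. All statements remain true with $x$ and $y$ interchanged.

\subsection{Modules supported along a curve}

\begin{definition}
A differential $R[U]$-module $X$ has \emph{slope $w$} if it is finitely generated over $R[U]$, and $H(X)[x^{-1},U^{-1}]$ is a nonzero free $\F[U^{\pm1}]$-module on which $x$ acts as $U^w$.
\end{definition}

\begin{lem}\label{slope}
Suppose that $X$ has slope $w$.
\begin{enumerate}
\item[(i)] There is a surjective $\F[U]$-linear map $\pi\colon H(X)\to\F[U]$ with $\pi x=U^w\pi$ and $\pi y=0$.
\item[(ii)] The module $\Cone(y\colon X\to X)$ has slope $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $xy=0$, the element $y$ acts by zero on $X[x^{-1}]$. So after inverting $x$ the cone in (ii) becomes $X[x^{-1}]\oplus X[x^{-1}]$. This proves (ii).

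For (i), choose a nonzero $\F[U^{\pm1}]$-linear functional on $H(X)[x^{-1},U^{-1}]$, and let $\pi$ be its pullback to $H(X)$. Then $\pi\ne0$, $\pi x=U^w\pi$ and $\pi y=0$. The module $H(X)$ is finitely generated over the Noetherian ring $R[U]$. Since $w>0$, it follows that the image of $\pi$ is a finitely generated $\F[U]$-submodule of $\F[U^{\pm1}]$. This image is therefore free of rank one, and we identify it with $\F[U]$.
\end{proof}

\begin{definition}
Let $X$ be a differential $R[U]$-module, and let $E$ be a differential $R$-module which is free of finite rank. We denote by $\Gamma(X,E)\subset H(X\ot_RE)$ the submodule of classes killed by a power of $x$ and by a power of $y$. We denote by $o(X,E)$ the least $k\ge0$ such that $U^k\,\Gamma(X,E)=0$, and set $o(X,E)=\infty$ if there is none.
\end{definition}

If $E'$ is a direct summand of $E$, then $o(X,E)\ge o(X,E')$.

\subsection{Three estimates}

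We will repeatedly use the following consequence of the long exact sequence: for a chain map $\varphi$, the cokernel of $H(\varphi)$ embeds into $H(\Cone(\varphi))$. The first estimate uses the additional vertex of the Auslander order.

\begin{prop}\label{long}
Let $E$ be as in \eqref{E}, and let $\ell=\ell_s$ for some $s$. Let $i\colon X'\to X$ and $j\colon X\to X'$ be maps of differential $R[U]$-modules such that $ji=x$. Assume that $X'$ has slope $w$ and that $yX'=0$. Then $o(X,E)\ge(\ell-1)w$.
\end{prop}

\begin{proof}
As $y$ acts by zero on $X'$, only the first sum in \eqref{E} contributes to the differential of $X'\ot_RE$. Hence the basis vectors $\xi_{2s-1}$ and $\xi_{2s}$ span a direct summand of $X'\ot_RE$ isomorphic to $\Cone(x^\ell\colon X'\to X')$. This gives an embedding
\[ H(X')/x^\ell H(X')\hookrightarrow H(X'\ot_RE). \]
Take $\pi$ as in Lemma \ref{slope}(i), and choose $n\in H(X')$ with $\pi(n)=1$. Let $\zeta$ be the image of $n$ under this embedding. It is killed by $x^\ell$ and by $y$, so $i_*\zeta\in\Gamma(X,E)$.

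Suppose that $U^ki_*\zeta=0$. Applying $j_*$ gives $U^kx\zeta=0$, that is, $U^kxn\in x^\ell H(X')$. Applying $\pi$ then gives $U^{k+w}\in U^{\ell w}\F[U]$. So $k\ge(\ell-1)w$.
\end{proof}

This says nothing when all arrows have length one, and the next two estimates deal with that case. Let $Q$ be the Koszul complex of $R$ on $x,y$. It has a basis $q_0,q_1,q_2,q_3$ with
\[ \partial q_0=xq_1+yq_2,\qquad \partial q_1=yq_3,\qquad \partial q_2=xq_3,\qquad \partial q_3=0 . \]

\begin{prop}\label{square}
If $X$ has slope $w$, then $o(X,Q)\ge w$.
\end{prop}

\begin{proof}
Put $Y=\Cone(y\colon X\to X)$, so that $X\ot_RQ=\Cone(x\colon Y\to Y)$. Then $H(Y)/xH(Y)$ embeds into $H(X\ot_RQ)$. Multiplication by $y$ is null-homotopic on $Y$, so the image lies in $\Gamma(X,Q)$. By Lemma \ref{slope}, the module $H(Y)/xH(Y)$ surjects onto $\F[U]/(U^w)$.
\end{proof}

\begin{prop}\label{twoterm}
Let $E$ be the cone of an $R$-linear map $\varphi\colon R\ot V_0\to R\ot V_1$, where $V_0$ and $V_1$ are finite-dimensional vector spaces. Suppose that there are $a,a'\in V_0$, $b\in V_1$, a functional $\beta\in V_1^*$ and integers $\ell,\ell'\ge1$ such that
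\[ \varphi(a)\equiv x^\ell b\pmod y,\qquad \varphi(a')\equiv y^{\ell'}b\pmod x,\qquad \beta(b)=1,\qquad \im(\beta\varphi)\subset(x^\ell,y). \]
If $X$ has slope $w$, then $o(X,E)\ge\ell w$.
\end{prop}

\begin{proof}
The cokernel of $\varphi_*\colon H(X)\ot V_0\to H(X)\ot V_1$ embeds into $H(X\ot_RE)$. Take $\pi$ as in Lemma \ref{slope}(i), choose $n\in H(X)$ with $\pi(n)=1$, and let $\zeta$ be the class of $n\ot b$. Since $xy=0$, we have
\[ \varphi_*(xn\ot a)=x^{\ell+1}n\ot b,\qquad \varphi_*(yn\ot a')=y^{\ell'+1}n\ot b . \]
Hence $\zeta\in\Gamma(X,E)$. The map $\pi\ot\beta$ sends the image of $\varphi_*$ into $U^{\ell w}\F[U]$, and it sends $U^kn\ot b$ to $U^k$. So $U^k\zeta=0$ implies $k\ge\ell w$.
\end{proof}

\subsection{Complexes with a linear differential}

\begin{lem}\label{linear}
Let $V$ be a vector space of dimension $2r+1$ with $r\ge1$. Let $\Phi,\Psi$ be operators of rank $r$ on $V$ satisfying \eqref{relations}. After possibly replacing $(V,\Phi,\Psi)$ by its dual, the complex $E=(R\ot V,\ x\Phi+y\Psi)$ satisfies $o(X,E)\ge w$ for every $w\geq1$ and every $X$ of slope $w$. Whether one has to dualize depends only on the isomorphism class of $(V,\Phi,\Psi)$, and the same choice works when $x$ and $y$ are interchanged in the definition of slope.
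\end{lem}

\begin{proof}
Suppose first that $\Phi\Psi\ne0$. View $V$ as a module over the algebra $\F[\Phi,\Psi]/(\Phi^2,\Psi^2)$. A vector $v$ with $\Phi\Psi v\ne0$ generates a free submodule, and this submodule is a direct summand because the algebra is self-injective. The corresponding summand of $E$ is isomorphic to $Q$, so Proposition \ref{square} applies.

Now suppose that $\Phi\Psi=0$. Put $V_1=\im\Phi+\im\Psi$ and choose a complement $V_0$. Both operators vanish on $V_1$, so $E$ is the cone of
\[ x\Phi+y\Psi\colon R\ot V_0\to R\ot V_1 . \]
If $\im\Phi\cap\im\Psi$ contains a vector $b\ne0$, write $b=\Phi a=\Psi a'$ with $a,a'\in V_0$. Then Proposition \ref{twoterm} applies, with $\ell=\ell'=1$ and any $\beta$ such that $\beta(b)=1$.

It remains to treat the case $\im\Phi\cap\im\Psi=0$. Here $\dim V_1=2r$, so $\dim V_0=1$. Since $\Phi$ and $\Psi$ are nonzero, both have kernel $V_1$. Their transposes therefore have the same nonzero image, and the previous case applies to the dual.

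All the conditions used to distinguish the cases are symmetric in $\Phi$ and $\Psi$, which gives the last assertion.
\end{proof}

\section{The torsion order of a satellite}\label{proofs}

\subsection{Comparison of the two sides}

We return to the module $M$ of a pattern $P$, and write $E=E(C)$.

\begin{prop}\label{compare}
One has $\Ord(P(C))\ge o(M,E)$.
\end{prop}

\begin{proof}
Put $\mathsf H=H(M\ot_RE)$ and $\Gamma=\Gamma(M,E)$. By \eqref{intertwine}, the map $f_x\ot\xi_0^*$ takes the action of $x$ to that of the automorphism $t$, so it kills $\Gamma$. The same holds for $f_y\ot\eta_0^*$. Hence $f_*\Gamma=0$, and $\Gamma$ lies in the image of the map $h$ of Corollary \ref{triangle}. We will show that every element of $h^{-1}(\Gamma)$ is $U$-torsion. This implies that $U^{\Ord(P(C))}$ kills $\Gamma$, as required.

After inverting $x$, the element $y$ becomes zero and the pairs $(\xi_{2i-1},\xi_{2i})$ in \eqref{E} span contractible summands. Together with \eqref{loc}, this gives $\mathsf H[x^{-1}]\simeq W$. Similarly, $\mathsf H[y^{-1}]\simeq W$.

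Now tensor over $\F[U]$ with the field $\F(U)$, and indicate this by a prime. The space $\HFK^-(P(C))'$ is one-dimensional, and so is $W'$ by Proposition \ref{support}. The exact triangle gives $\dim\mathsf H'\le2$, with equality only if $h'$ is injective.

The operators $x$ and $y$ on the finite-dimensional space $\mathsf H'$ commute and have product zero. So $\mathsf H'$ is the direct sum of a part on which $x$ is invertible, a part on which $y$ is invertible, and a part on which both are nilpotent. The first two parts are $\mathsf H'[x^{-1}]$ and $\mathsf H'[y^{-1}]$, and each has dimension one. Therefore $\dim\mathsf H'=2$, the map $h'$ is injective, and the third part is zero. The third part contains $\Gamma'$, so $\Gamma'=0$. Consequently $h^{-1}(\Gamma)'=0$, which is what we wanted.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $w\ne0$. The mirror of $P(C)$ is a satellite of the mirror of $C$ with the same $|w|$, and $\Ord$ is invariant under mirroring. So we are free to replace $C$ by its mirror at the outset.

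Suppose that $c=-|w|$. Then \eqref{loc} and Proposition \ref{support} show that $M$ and $M^x$ have slope $|w|$. If instead $c=|w|$, they show the same for $M$ and $M^y$, with $x$ and $y$ interchanged in the definition of slope. Our choices of mirror below do not depend on this sign, and the arguments are symmetric in $x$ and $y$. So we treat the first case. By Proposition \ref{compare}, it suffices to bound $o(M,E)$ from below.

Apply Proposition \ref{long} with $X=M$ and $X'=M^x$, the maps $i_x$ and $j_x$, and $\ell=\Ord(C)$. This gives
\[ o(M,E)\ge(\Ord(C)-1)\,|w| , \]
which proves the first assertion when $\Ord(C)\ge2$.

Since $C$ is nontrivial, the only other possibility is $\Ord(C)=1$. Then $r\ge1$ and all the $\ell_i$ equal $1$. So the differential of $E$ is $x\Phi+y\Psi$, where $\Phi$ and $\Psi$ have rank $r$ and satisfy \eqref{relations}. Dualizing $(V,\Phi,\Psi)$ amounts to mirroring $C$. By Lemma \ref{linear}, for a suitable choice of mirror we have $o(M,E)\ge|w|$. This completes the proof of the first assertion.

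For the second assertion, recall that the complex of an L-space knot is a staircase \cite{OSl}, whose standard basis is both vertically and horizontally simplified. After mirroring if necessary, $E$ has a basis $a_0,\dots,a_r,b_1,\dots,b_r$ with
\[ \partial b_i=0,\qquad \partial a_i=x^{\ell_i}b_i+y^{\ell'_{i+1}}b_{i+1}, \]
where the terms involving $b_0$ and $b_{r+1}$ are omitted. Here $(\ell_i')$ is a permutation of $(\ell_i)$. Choose $s$ with $\ell_s=\Ord(C)$. Proposition \ref{twoterm}, with $b=b_s$, $a=a_s$, $a'=a_{s-1}$ and $\beta=b_s^*$, gives $o(M,E)\ge\Ord(C)\,|w|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{main} we have $\Ord(K)\ge|w|$. The torsion order is at most the unknotting number \cite{AE} and at most the proper rational unknotting number \cite{Ef}. For a ribbon knot it is at most the fusion number \cite{JMZ}. This gives (i) and (ii).

For (iii), a vertical arrow of length $\ell$ joins generators of $\widehat{\HFK}$ whose $\delta$-gradings differ by $\ell-1$. So two of the $\delta$-gradings of $\widehat{\HFK}(K)$ differ by at least $|w|-1$. By \cite{Lo}, such a difference is at most the Turaev genus.

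Alternating knots have $\widehat{\HFK}$ in a single $\delta$-grading \cite{OSa}, so their torsion order is at most one. A crossing change alters the torsion order by at most one, because it induces maps on $\HFK^-$ in both directions whose compositions are multiplication by $U$ \cite{AE}. Hence at least $|w|-1$ crossing changes are needed to make $K$ alternating.
\end{proof}

\begin{rmk}
For the core of the solid torus one can take $N=L\ot\F[U]$, with the two products $l_0\rho_3$ and $l_1\rho_{23}$ in \eqref{L} changed to $Ul_2$. Then $H(M)\simeq\F[U]\oplus\F[U^{\pm1}]$, where $(x,y)$ acts as $(0,U)$ on the first summand and as $(U^{-1},0)$ on the second. In this case $\Gamma(M,E(C))$ is exactly the torsion submodule of $\HFK^-(C)$, and Proposition \ref{compare} is an equality.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AE} A.~Alishahi, E.~Eftekhary, \emph{Knot Floer homology and the unknotting number}, Geom. Topol. 24 (2020).

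\bibitem{BD} I.~Burban, Y.~Drozd, \emph{Tilting on non-commutative rational projective curves}, Math. Ann. 351 (2011).

\bibitem{CZZ} D.~Chen, I.~Zemke, H.~Zhou, \emph{L-space satellite operators and knot Floer homology}, preprint (2024).

\bibitem{CH} W.~Chen, J.~Hanselman, \emph{Satellite knots and immersed Heegaard Floer homology}, preprint (2023).

\bibitem{Ef} E.~Eftekhary, \emph{Rational tangle replacements and knot Floer homology}, preprint (2022).

\bibitem{HRW} J.~Hanselman, J.~Rasmussen, L.~Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37 (2024).

\bibitem{HW} J.~Hanselman, L.~Watson, \emph{Cabling in terms of immersed curves}, Geom. Topol. 27 (2023).

\bibitem{HKP} J.~Hom, S.~Kang, J.~Park, \emph{Ribbon knots, cabling, and handle decompositions}, Math. Res. Lett. 28 (2021).

\bibitem{HLP} J.~Hom, T.~Lidman, J.~Park, \emph{Unknotting number and cabling}, preprint (2022).

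\bibitem{JMZ} A.~Juh\'asz, M.~Miller, I.~Zemke, \emph{Knot cobordisms, bridge index, and torsion in Floer homology}, J. Topol. 13 (2020).

\bibitem{KWZ} A.~Kotelskiy, L.~Watson, C.~Zibrowius, \emph{A mnemonic for the Lipshitz--Ozsv\'ath--Thurston correspondence}, Algebr. Geom. Topol. 23 (2023).

\bibitem{LPe} Y.~Lekili, T.~Perutz, \emph{Arithmetic mirror symmetry for the 2-torus}, preprint (2012).

\bibitem{LP} Y.~Lekili, A.~Polishchuk, \emph{Homological mirror symmetry for higher dimensional pairs of pants}, Compos. Math. 156 (2020).

\bibitem{LOT} R.~Lipshitz, P.~Ozsv\'ath, D.~Thurston, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. 254 (2018), no.~1216.

\bibitem{Lo} A.~Lowrance, \emph{On knot Floer width and Turaev genus}, Algebr. Geom. Topol. 8 (2008).

\bibitem{OSa} P.~Ozsv\'ath, Z.~Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. 7 (2003).

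\bibitem{OS} P.~Ozsv\'ath, Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem{OSg} P.~Ozsv\'ath, Z.~Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).

\bibitem{OSl} P.~Ozsv\'ath, Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem{Ra} J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University (2003).

\bibitem{ST1} M.~Scharlemann, A.~Thompson, \emph{Unknotting number, genus, and companion tori}, Math. Ann. 280 (1988).

\bibitem{ST2} M.~Scharlemann, A.~Thompson, \emph{Link genus and the Conway moves}, Comment. Math. Helv. 64 (1989).

\bibitem{Sch1} H.~Schubert, \emph{Knoten und Vollringe}, Acta Math. 90 (1953).

\bibitem{Sch2} H.~Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. 61 (1954).

\bibitem{Z} I.~Zemke, \emph{Bordered manifolds with torus boundary and the link surgery formula}, preprint (2021).

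\end{thebibliography}

\end{document}
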